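# Power-free numbers in short intervals and arithmetic progressions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that $(x,x+h]$ contains the expected number of squarefree integers once $h\ge x^{(2-\sqrt2)/4+\varepsilon}$. The exponent $0.1464\ldots$ replaces the exponent $1/5$ of Filaseta and Trifonov and its refinement $1/5-\eta$ by Pandey. We also show that the squarefree integers up to $x$ are equidistributed in the reduced classes to every modulus $q\le x^{(3+\sqrt3)/6-\varepsilon}$, where $(3+\sqrt3)/6=0.7886\ldots$. Both results extend to $k$-free numbers.

## 1. Introduction

Fix $k\ge2$. An integer is *$k$-free* if it is not divisible by the $k$th power of a prime.

### Short intervals

The gaps between $k$-free numbers near $x$ are conjectured to be $O(x^\varepsilon)$. Granville [Gr] deduced this from the $abc$ conjecture. The main unconditional exponents are:

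* $1/(2k)+\varepsilon$, by Halberstam and Roth [HR];
* $1/5+\varepsilon$ for $k=2$, by Filaseta and Trifonov [FT];
* $1/(2k+1)+\varepsilon$ for all $k$, by Trifonov [Tr];
* $1/5-\eta$ for $k=2$, by Pandey [P1], made explicit in [P2] with $\eta$ roughly $2\cdot10^{-5}$.

To my knowledge the last two are the current records. Put
$$\gamma_k=\frac{1-\sqrt{1-1/k}}2=\frac1{2k+2\sqrt{k(k-1)}}.$$
This is the smaller root of $\gamma(1-\gamma)=1/(4k)$.

**Theorem 1.** *For every $\varepsilon>0$ there is $\delta=\delta(k,\varepsilon)>0$ such that, for $x^{\gamma_k+\varepsilon}\le h\le x$, the number of $k$-free integers in $(x,x+h]$ is*
$$\frac h{\zeta(k)}+O_{k,\varepsilon}(hx^{-\delta}).$$

Thus the gaps between $k$-free numbers near $x$ are $O(x^{\gamma_k+\varepsilon})$. We have $\gamma_2=0.1464\ldots$, $\gamma_3=0.0917\ldots$ and $\gamma_k\sim1/(4k)$. This improves the record for every $k$.

### Arithmetic progressions

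For general moduli $q$, Prachar [Pr] proved equidistribution of the $k$-free numbers when $x\ge q^{1+1/k+\varepsilon}$. For $k=2$ this is the range $q\le x^{2/3-\varepsilon}$; see also Hooley [Ho]. Nunes [Nu] replaced $2/3$ by $25/36$ for squarefree $q$. Mangerel [Ma] reached $196/261=0.7509\ldots$ for smooth squarefree $q$.

The least squarefree number in a reduced class is $O(q^{13/9+\varepsilon})$ by Heath-Brown [H1]. For squarefree $q$ it is $O(q^{36/25+\varepsilon})$ by [Nu].

**Theorem 2.** *Let $1\le q\le x$ and $(a,q)=1$. The number of positive $k$-free integers up to $x$ that are congruent to $a$ modulo $q$ is*
$$\frac xq\prod_{p\nmid q}(1-p^{-k})+O_{k,\varepsilon}\Big(x^\varepsilon\big(x/q^{\sqrt3-1}\big)^{1/k}\Big).$$

This is an asymptotic formula when $x\ge q^{1+(2-\sqrt3)/(k-1)+\varepsilon}$. In particular, for every modulus, the least squarefree number in a reduced class is $O(q^{3-\sqrt3+\varepsilon})$, where $3-\sqrt3=1.2679\ldots$.

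The conjectured ranges $h\ge x^\varepsilon$ and $q\le x^{1-\varepsilon}$ remain open.

### The method

Both problems ask how often the root $n=(x/m)^{1/k}$, or the modular root $n\equiv(a/m)^{1/k}$, gives an integer point $(n,m)$ in a prescribed region.

Restricting to nearby roots is suggested by Baier's treatment of modular square roots [Ba]. He restricts to short differences, clears the roots to obtain a polynomial congruence, and sorts the cases by the successive minima of a lattice. In the degenerate case the congruence becomes an equation over $\mathbb Z$, and a divisor bound applies. In the full-rank case the covolume controls the count.

We use a lattice of polynomials of large degree, whereas his lattice has rank two. No theorem of [Ba] is needed. Lattices of polynomials belong to the determinant method of Bombieri–Pila [BP] and Heath-Brown [H2, H3], and to Coppersmith's method [Co, St]. They place the solutions in a short window on an auxiliary curve. The difficulty is that this curve may have high genus and many points.

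The main new step is to choose each window's length adaptively, stopping where the equation of its curve has size about $1$. A covolume comparison then shows that a curve with many points occupies a correspondingly long window. The size of a defining equation was exploited in a related way by Ellenberg–Venkatesh [EV] and Walsh [Wa].

## 2. The lattice of a window

Theorem 1 will follow from this estimate.

**Proposition 3.** *Fix $0<\tau<1/2$ and put $T=x^\tau$. Suppose that $N\ge T$ and $M:=x/N^k\ge T$. Then the set*
$$\mathcal A=\{(n,m)\in\mathbb Z^2:\ N<n\le2N,\ x<mn^k\le x+T\}$$
*satisfies*
$$|\mathcal A|\ll_{k,\tau,\varepsilon}x^{\kappa+\varepsilon},\qquad \kappa=\frac1{4k(1-\tau)}.$$

In §§2–4, $x$ is large. Implied constants may depend on $k,\tau,\varepsilon$ and on a bound for the degrees of the polynomials involved. Terms $o(1)$ tend to zero as $x\to\infty$, uniformly in all other data.

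Write
$$N=x^\alpha,\qquad M=x^\beta,\qquad \lambda=1-\tau,\qquad Z=x^{-\lambda},\qquad \sigma=\alpha\beta/\lambda.$$
Then $k\alpha+\beta=1$ and $\alpha,\beta\ge\tau$. Consequently
$$\sigma\le\kappa\le\tfrac14,\qquad \alpha+\beta\le\lambda.\tag{1}$$
Since $n^k>T$, a point of $\mathcal A$ is determined by its first coordinate.

The *weight* of $n^im^j$ is $\alpha i+\beta j$. The weight of a nonzero polynomial is the largest weight of its monomials. Weight is additive under multiplication.

A *window* is an interval $I=(n_0,n_0+YN]$ obtained from $(N,2N]$ by repeated bisection. We write
$$Y=x^{-s},\qquad \theta=\sqrt{s/\sigma},$$
and consider only $0\le s\le1$. Put
$$\Omega_I=\{(n,m)\in\mathbb R^2:\ n\in\overline I,\ x\le mn^k\le x+T\}.$$
With $m_0=x/n_0^k\asymp M$, this region is parametrized by
$$n=n_0(1+y),\qquad m=m_0(1+z)(1+y)^{-k},\qquad 0\le y\le YN/n_0,\quad 0\le z\le Z.$$

For $F\in\mathbb R[n,m]$, let $|F|_I=\sup_{\Omega_I}|F|$. Let $\|F\|_I$ be the root mean square of $F$ over the $(y,z)$-rectangle, which is a Euclidean norm. If $F=\sum c_{ij}n^im^j$ has degree at most $D$, then
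$$F^*(y,z):=(1+y)^{kD}F=\sum c_{ij}n_0^im_0^j(1+y)^{i+k(D-j)}(1+z)^j\tag{2}$$
is a polynomial of bounded degree. Write $F^*=\sum F^*_{ab}y^az^b$.

**Lemma 4.** *For polynomials of bounded degree,*
$$|F|_I\asymp\|F\|_I\asymp\max_{a,b}|F^*_{ab}|Y^aZ^b,\qquad |FG|_I\asymp|F|_I|G|_I.$$
*If $I$ is one half of the window $I'$, then $|F|_{I'}\ll|F|_I$.*

*Proof.* We have $1\le1+y\le2$ and $YN/n_0\asymp Y$. After rescaling the rectangle, the claims concern polynomials of bounded degree on the unit square. The first and last follow from the equivalence of norms on a finite-dimensional space. The product estimate follows by compactness, because a product of nonzero polynomials is nonzero. ∎

Let $V_\Lambda$ be the lattice spanned over $\mathbb Z$ by the monomials of weight at most $\Lambda$. Let $\Delta_I(\Lambda)$ be its covolume for $\|\cdot\|_I$.

**Lemma 5.** *There is $C=C(\tau)$ such that, for $\Lambda\ge1$,*
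$$\Delta_I(\Lambda)\ll_\Lambda x^{(1-\theta)\Lambda^3/(3\alpha\beta)+C\Lambda^2}.$$

*Proof.* The rank $R$ of $V_\Lambda$ satisfies $\Lambda^2/(2\alpha\beta)\le R\ll_\tau\Lambda^2$. The weights of its monomials sum to $\Lambda^3/(3\alpha\beta)+O_\tau(\Lambda^2)$.

By Lemma 4 we may compute the covolume, up to a bounded factor, from the vectors $(F^*_{ab}Y^aZ^b)_{a,b}$. For $F=n^im^j$, the entry indexed by $(a,b)$ is $O_\Lambda(x^{\alpha i+\beta j}x^{-sa-\lambda b})$, by (2). By the Cauchy–Binet formula, it suffices to bound from below the sum of $sa+\lambda b$ over $R$ distinct pairs of nonnegative integers.

We may assume $s>0$. At most $(u+2)^2/(2s\lambda)$ pairs have $sa+\lambda b\le u$. So the $r$th smallest value is at least $\sqrt{2s\lambda r}-2$. The sum is therefore at least
$$\tfrac23\sqrt{2s\lambda}\,R^{3/2}-2R\ \ge\ \frac{\theta\Lambda^3}{3\alpha\beta}-O_\tau(\Lambda^2).\qquad∎$$

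The next lemma limits the length of a window on which an integer polynomial is small.

**Lemma 6.** *Let $G\in\mathbb Z[n,m]$ be nonconstant, of degree at most $D$, with $|G|_I<1$. Then:*

1. *The coefficients of $G$ are $O(x^{O(1)})$.*
2. *$s\ge\alpha\beta-o(1)$.*
3. *If $G=cm-B(n)$ with $c$ a nonzero constant, then $s\ge\sigma-o(1)$.*

*Proof.* Let $G=\sum c_{ij}n^im^j$ have support $S$ and weight $\omega\ge\tau$. For a nonzero real polynomial $\Phi(u,v)$ supported in $S$, put
$$\Phi^\circ(y,z)=(1+y)^{kD}\,\Phi\big(1+y,(1+z)(1+y)^{-k}\big).$$
Let $z^b$ be the lowest power of $z$ in $\Phi^\circ$, and let $y^a$ be the lowest power of $y$ in its coefficient. Let $E$ be the finite set of pairs $(a,b)$ arising as $\Phi$ varies.

The linear map $\Phi\mapsto(\Phi^\circ_{ab})_{(a,b)\in E}$ is injective. It depends only on $k,D,S$, and there are finitely many possible $S$. Hence one of these coefficients is $\gg$ the largest coefficient of $\Phi$, in absolute value.

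Take $\Phi(u,v)=G(n_0u,m_0v)$, so that $\Phi^\circ=G^*$. Lemma 4 gives, for some $(a,b)\in E$,
$$1>|G|_I\gg Y^aZ^b\max_{i,j}|c_{ij}|N^iM^j.$$
This proves part 1. Since the $c_{ij}$ are integers, it also gives
$$\omega\le sa+\lambda b+o(1).\tag{3}$$

We claim that every $(a,b)\in E$ satisfies
$$\alpha\beta a+b\le\omega.\tag{4}$$
The irreducible polynomial $u^kv-1$ has weight $1$ and becomes $z$ under our substitution. So a polynomial $\Phi$ giving the pair $(a,b)$ factors as $(u^kv-1)^b\Phi_1$. Here $\Phi_1$ has weight at most $\omega-b$, and $\Phi_1(u,u^{-k})$ is a nonzero Laurent polynomial vanishing to order $a$ at $u=1$. Its exponents lie between $-k(\omega-b)/\beta$ and $(\omega-b)/\alpha$. Therefore
$$a\le(\omega-b)\Big(\frac k\beta+\frac1\alpha\Big)=\frac{\omega-b}{\alpha\beta},$$
which is (4).

If $a=0$, then (3) and (4) give $\omega\le\lambda\omega+o(1)$, which is impossible. So $a\ge1$, and the same two inequalities give part 2.

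For part 3, let $d=\deg B$, with $d=0$ if $B=0$. Every nonzero $\Phi$ supported in $S$ gives a nonzero Laurent polynomial $\Phi(u,u^{-k})$ with at most $d+2$ terms. By the Vandermonde determinant, it vanishes at $u=1$ to order at most $d+1$. Thus $b=0$. Since $\omega=\max(\beta,d\alpha)$, we get from (1) that
$$a\le d+1\le\frac\omega\alpha+\frac\omega\beta\le\frac\omega\sigma.$$
Now (3) proves part 3. ∎

## 3. Curves whose equation is not small

**Lemma 7.** *Let $G$ be irreducible in $\mathbb Z[n,m]$, of degree at most $D$, of positive degree in $m$, and with coefficients $O(x^{O(1)})$. Let $\omega$ be its weight, and suppose that $|G|_I\gg1$. Then $G$ has $O(x^{\rho+\varepsilon})$ integer zeros in $\Omega_I$, where*
$$\rho=\frac{2\alpha\beta}{\omega}\max(0,1-\theta).$$

*Proof.* **Reduction to a residue class.** Write $G_m=\partial G/\partial m$. By Bézout's theorem, $O(1)$ zeros of $G$ have $G_m=0$. At any other integer zero in $\Omega_I$, the value of $G_m$ is a nonzero integer of size $x^{O(1)}$. It has $O(1)$ prime factors exceeding $x^\varepsilon$.

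By Bertrand's postulate we can therefore fix $O(1)$ primes $p$ with
$$x^{\rho+\varepsilon}<p\ll x^{\rho+\varepsilon}$$
such that each remaining zero has $p\nmid G_m$ for one of them. For each $p$, at most $Dp$ classes $(n,m)$ modulo $p$ have $G\equiv0$ and $G_m\not\equiv0$. Let $\mathcal P$ be the set of integer zeros in $\Omega_I$ belonging to one such class. It suffices to prove $|\mathcal P|\ll1$.

Fix $(n_1,m_1)\in\mathcal P$. By the $p$-adic implicit function theorem there is $\phi\in\mathbb Z_p[[u]]$ such that $m=\phi(n-n_1)$ on $\mathcal P$. So on $\mathcal P$ every integer polynomial is given by a power series over $\mathbb Z_p$ in $n-n_1$, and $p\mid n-n_1$. When a determinant of such values is expanded, only terms with distinct powers of $n-n_1$ survive. Thus, as in [H2],
$$p^{r(r-1)/2}\ \big|\ \det\big(F_i(P_j)\big)_{1\le i,j\le r}\qquad(F_i\in\mathbb Z[n,m],\ P_j\in\mathcal P).\tag{5}$$

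**A lower bound for the covolume.** Let $L$ be a large integer, to be chosen independently of $x$. Suppose that $|\mathcal P|>LD^2/\tau$. For $1\le l\le L$, put
$$Q_l=V_{l\omega}/GV_{(l-1)\omega}.$$
By Gauss's lemma and the additivity of weight,
$$GV_{(l-1)\omega}=V_{l\omega}\cap G\,\mathbb Q[n,m].$$
Hence $Q_l$ is a lattice. Give it the quotient norm.

Let $n^{i_0}m^{j_0}$ be a monomial of $G$ of weight $\omega$. The rank $r_l$ of $Q_l$ equals the number of monomials of weight at most $l\omega$ that are not divisible by this monomial. So
$$r_l=l\omega\Big(\frac{i_0}\beta+\frac{j_0}\alpha\Big)+O(1)=\frac{l\omega^2}{\alpha\beta}+O(1),\tag{6}$$
with a constant independent of $l$ and $L$.

Polynomials in $V_{l\omega}$ have degree at most $LD/\tau$. By Bézout's theorem, one that vanishes on $\mathcal P$ is divisible by $G$. We can therefore choose $r_l$ points of $\mathcal P$ such that evaluation at them is an injection $Q_l\to\mathbb Z^{r_l}$.

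By (5), the image has covolume at least $p^{r_l(r_l-1)/2}$. Evaluation kills all real multiples of $G$, and $|F(P)|\ll_L\|F\|_I$ for $P\in\Omega_I$. So the map has operator norm $O_L(1)$ for the quotient norm. It follows that
$$\operatorname{covol}(Q_l)\gg_Lp^{r_l(r_l-1)/2}.$$

Since $|G|_I\gg1$, Lemma 4 gives $\|GF\|_I\gg_L\|F\|_I$ on the real span of $V_{(l-1)\omega}$. Consequently
$$\Delta_I(l\omega)=\operatorname{covol}(Q_l)\operatorname{covol}(GV_{(l-1)\omega})\gg_Lp^{r_l(r_l-1)/2}\,\Delta_I((l-1)\omega).$$
Multiply these inequalities for $l=1,\dots,L$, using $\Delta_I(0)=1$ and (6). We obtain
$$\frac{\log\Delta_I(L\omega)}{\log x}\ge(\rho+\varepsilon)\frac{L^3\omega^4}{6\alpha^2\beta^2}-O(L^2)-o(1).$$

**Comparison.** Lemma 5 bounds the left side above by
$$(1-\theta)\frac{L^3\omega^3}{3\alpha\beta}+O(L^2)+o(1)\ \le\ \rho\,\frac{L^3\omega^4}{6\alpha^2\beta^2}+O(L^2)+o(1).$$
The constants in both terms $O(L^2)$ are independent of $L$, and $\omega\ge\tau$. Taking first $L$ and then $x$ large gives a contradiction. Hence $|\mathcal P|\le LD^2/\tau$. ∎

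## 4. Short intervals

### Proof of Proposition 3

Let $\varepsilon$ be small.

**Every short window has a small polynomial.** If $s\ge\sigma+\varepsilon$, then $\theta\ge\sqrt{1+\varepsilon}$. By Lemma 5 there is $\Lambda=\Lambda(\tau,\varepsilon)$ with $\Delta_I(\Lambda)\ll x^{-1}$. Minkowski's theorem gives a nonzero $F\in V_\Lambda$ with $|F|_I=o(1)$. By Lemma 4, some nonconstant irreducible factor $G$ of $F$ has $|G|_I<1$. Its degree is at most $D:=\lceil\Lambda/\tau\rceil$.

**Choice of windows.** Call a window $I$ *captured* if $|G|_I<1$ for some nonconstant irreducible $G\in\mathbb Z[n,m]$ of degree at most $D$. By the previous paragraph, the maximal captured windows partition $(N,2N]$, and each has
$$s\le\sigma+2\varepsilon\le\kappa+2\varepsilon.\tag{7}$$

Fix a maximal captured window $I$ and a corresponding $G$, of weight $\omega$. Let $\mathcal A_I$ be the set of points of $\mathcal A$ with $n\in I$. The polynomial $G$ vanishes on $\mathcal A_I$, because its values there are integers of absolute value less than $1$.

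By Lemma 6, the coefficients of $G$ are $O(x^{O(1)})$, and
$$\theta\ge\sqrt\lambda-o(1).\tag{8}$$
In particular $I\ne(N,2N]$, so $I$ is one half of a window $I'$. By maximality, $|G|_{I'}\ge1$. Lemma 4 now gives $|G|_I\gg1$.

We claim that
$$|\mathcal A_I|\ll Yx^{\kappa+4\varepsilon}.\tag{9}$$
By (7), this holds whenever $|\mathcal A_I|\ll x^{2\varepsilon}$. There are four cases.

*Case 1: $G$ does not involve $m$.* There are at most $D$ values of $n$, so $|\mathcal A_I|\le D$.

*Case 2: $G=A(n)m-B(n)$ with $A$ nonconstant.* The polynomials $A$ and $B$ are coprime, so their resultant is a nonzero integer of size $x^{O(1)}$. At an integer zero of $G$, the number $A(n)$ divides $B(n)$, and hence divides the resultant. The divisor bound gives $|\mathcal A_I|\ll x^\varepsilon$.

*Case 3: $G=cm-B(n)$ with $c$ a nonzero constant.* Part 3 of Lemma 6 gives $\theta\ge1-o(1)$. Lemma 7 then gives $|\mathcal A_I|\ll x^{2\varepsilon}$.

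*Case 4: $G$ has degree at least $2$ in $m$.* Here $\omega\ge2\beta$. If $\theta\ge1$, Lemma 7 gives $|\mathcal A_I|\ll x^\varepsilon$. Otherwise, since $s=\sigma\theta^2$, it gives
$$|\mathcal A_I|\ll Yx^{g(\theta)+\varepsilon},\qquad g(\theta)=\sigma\theta^2+\alpha(1-\theta).$$
The function $g$ is convex, and $g(1)=\sigma\le\kappa$. The numbers $k\alpha$ and $\beta+1-\sqrt\lambda$ have sum $2-\sqrt\lambda$, so
$$g(\sqrt\lambda)=\alpha\big(\beta+1-\sqrt\lambda\big)\le\frac{(2-\sqrt\lambda)^2}{4k}\le\frac1{4k\lambda}=\kappa.$$
The last inequality is $\sqrt\lambda(2-\sqrt\lambda)\le1$. By (8) and convexity, $g(\theta)\le\kappa+o(1)$.

This proves (9). The numbers $Y$ sum to $1$ over the partition, so $|\mathcal A|\ll x^{\kappa+4\varepsilon}$. ∎

### Proof of Theorem 1

We may assume that $\varepsilon$ is small. Put $\tau=\gamma_k+\varepsilon/2$ and $T=x^\tau$. Then $\tau(1-\tau)>1/(4k)$, so $\kappa<\tau$. The required count is
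$$\sum_{n\ge1}\mu(n)\,\#\{m:\ x<mn^k\le x+h\}.$$
The terms with $n\le2T$ contribute $h/\zeta(k)+O(T+h/T)$. Split the others into $O(\log x)$ ranges $N<n\le2N$ with $N\ge2T$.

In the ranges with $x/N^k<2T$ we have $m<4T$. Their total contribution is
$$\ll\sum_{m<4T}\big(1+hx^{1/k-1}m^{-1/k}\big)\ll T+h(T/x)^{1-1/k}.$$

For each remaining range, cover $(x,x+h]$ by $O(h/T)$ intervals $(x',x'+T]$ with $x\le x'\le2x$. Since $T\le(x')^\tau\le2T$, Proposition 3 applies at $x'$. These ranges contribute $O(hx^{\kappa-\tau+\varepsilon'})$ in total, for any $\varepsilon'>0$.

Take $\varepsilon'=(\tau-\kappa)/2$. As $T\le hx^{-\varepsilon/2}$, every error term is $O(hx^{-\delta})$ for some $\delta>0$. ∎

## 5. Arithmetic progressions

We start with fresh notation. Assume that $x$ is large and $1\le a\le q$. Put
$$P=\big(x/q^{\sqrt3-1}\big)^{1/k}\ge(x/q)^{1/k}.$$
The count in Theorem 2 is
$$\sum_{(n,q)=1}\mu(n)\,\#\{m\ge1:\ mn^k\le x,\ mn^k\equiv a\ (\mathrm{mod}\ q)\}.$$
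The terms with $n\le P$ give the stated main term, with error $O(P+xq^{-1}P^{1-k})=O(P)$. It therefore suffices to prove, for $P\le N\le x^{1/k}$, that
$$\mathcal B=\{(n,m)\in\mathbb N^2:\ N<n\le2N,\ mn^k\le x,\ mn^k\equiv a\ (\mathrm{mod}\ q)\}$$
has $O(Px^\varepsilon)$ elements. On $\mathcal B$ we have $m<x/P^k\le q$, so $n$ determines $m$.

Here the windows are residue classes of $n$. The trapezoidal set of monomials in the next lemma is of the type used by Boneh and Durfee [BD].

**Lemma 8.** *There is $D=D(k,\varepsilon)$ with the following property. If $d\ge Px^\varepsilon$ and $(d,q)=1$, then the points of $\mathcal B$ with $n\equiv r\pmod d$ lie on a curve of degree at most $D$, for each $r$.*

*Proof.* For a large integer $J$, put $A=\lfloor J/\sqrt3\rfloor$ and
$$S=\{(i,j):\ 0\le j<J,\ 0\le i<k(j+A)\}.$$
Put $e(i,j)=\min(j,\lfloor i/k\rfloor)$. Let $U,V,W$ be the sums over $S$ of $i$, $j$ and $e(i,j)$ respectively. Direct summation gives
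$$V=k\sum_{j<J}j(j+A)=kJ^3\Big(\frac13+\frac1{2\sqrt3}\Big)+O(J^2),$$
$$U=\frac{k^2}2\sum_{j<J}(j+A)^2+O(J^2)=kV+O(J^2),$$
$$W=V-k\sum_{j<J}\frac{j(j+1)}2=(\sqrt3-1)V+O(J^2).$$

Let $\Delta$ be the determinant of the monomials $n^im^j$, $(i,j)\in S$, evaluated at any $|S|$ of the points in question.

Replacing each $n^im^j$ by $(n-r)^im^j$ is a unitriangular change of basis. Hence $d^U\mid\Delta$.

Replacing each $n^im^j$ by $(mn^k-a)^en^{i-ke}m^{j-e}$, with $e=e(i,j)$, is also unitriangular. Indeed $(i-kl,j-l)\in S$ for $0\le l\le e$. Hence $q^W\mid\Delta$.

Since $(d,q)=1$, the determinant is divisible by
$$d^Uq^W\ge\big(P^kq^{\sqrt3-1}\big)^Vx^{\varepsilon U-O(J^2)}=x^{V+\varepsilon U-O(J^2)}.$$
On the other hand,
$$|\Delta|\ll_JN^U(x/N^k)^V\le x^{V+O(J^2)}.$$
As $U\gg J^3$, we get $\Delta=0$ when $J$ is large in terms of $k$ and $\varepsilon$. The evaluation matrix therefore has rank less than $|S|$, which gives the curve. ∎

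We use the theorem of Bombieri and Pila [BP]: an absolutely irreducible plane curve of degree $f\ge2$ has $O_{f,\varepsilon}(X^{1/f+\varepsilon})$ integer points in $[-X,X]^2$, uniformly in its coefficients.

**Lemma 9.** *An irreducible complex curve $\Gamma$ of degree at most $D$ contains $O_{k,D,\varepsilon}((x/q)^{1/k}x^\varepsilon)$ points of $\mathcal B$.*

*Proof.* We may assume that $\Gamma$ contains $D^2+1$ points of $\mathcal B$. By Bézout's theorem, these determine its equation $G$ up to a scalar among polynomials of degree at most $\deg\Gamma$. By Cramer's rule, we may take $G$ to have integer coefficients of size $x^{O(1)}$.

If $G(0,m)$ is a nonzero constant, then $n$ divides that constant at every integer point. The divisor bound then proves the lemma.

Otherwise $\Gamma$ meets the line $n=0$ in the affine plane. The function $mn^k$ is not identically zero on $\Gamma$, and it vanishes to order at least $k$ at a place above the intersection point. Hence $t=(mn^k-a)/q$ is nonconstant on $\Gamma$, and its degree $e=[\mathbb C(\Gamma):\mathbb C(t)]$ satisfies $k\le e\le(k+1)D$. On $\mathcal B$, the value of $t$ is an integer in $[0,x/q]$.

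By the primitive element theorem, there is an integer $c=O(1)$ with $\mathbb C(\Gamma)=\mathbb C(t,n+cm)$. For a large fixed integer $E$, put
$$w=n+cm+t^E;$$
compare [SZ] for this substitution. The map $(t,w)$ sends $\Gamma$ birationally to a plane curve of bounded degree. That degree is at least the degree of the function $w$, which is at least $kE-D$.

Put $B=x^{1+\varepsilon}/q$. Choose $E$ so large that $E\varepsilon\ge1$, $kE-D\ge2$ and $E/(kE-D)\le1/k+\varepsilon$. Our points map to integer points of size $O(B^E)$. By Bombieri–Pila there are $O(B^{1/k+\varepsilon}x^\varepsilon)$ images. Each has at most $e$ preimages. Renaming $\varepsilon$ completes the proof. ∎

### Proof of Theorem 2

We vary the modulus $d$ one prime at a time, an idea due to Salberger [Sa].

Put $L=x^\varepsilon$. Let $\mathcal L$ be the set of primes in $(L,2L]$ not dividing $q$, so that $|\mathcal L|\gg L/\log x$. Let $K=O(1)$ be the least integer with $L^K\ge Px^{2\varepsilon}$.

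Consider the products $d$ of $K$ primes from $\mathcal L$, with repetition allowed. For each such $d$ and each class modulo $d$, fix a curve given by Lemma 8. For $z\in\mathcal B$, choose an irreducible component $\Gamma_d(z)$, passing through $z$, of the curve attached to the class of $z$.

**The component rarely depends on $d$.** Suppose that $d$ and $d'$ differ in one prime factor. Then $\operatorname{lcm}(d,d')\le(2L)^{K+1}$. In a fixed class of $n$ to this modulus, a point with $\Gamma_d(z)\ne\Gamma_{d'}(z)$ lies on two distinct components of two fixed curves. By Bézout's theorem there are at most $D^2$ such points in the class.

Any two products are connected by at most $K$ such changes. Thus, for any $d$ and $d'$,
$$\#\{z\in\mathcal B:\ \Gamma_d(z)\ne\Gamma_{d'}(z)\}\ll L^{K+1}.\tag{10}$$

**A random $d$ separates the points on a component.** Fix one product $d_0$. Choose the $K$ prime factors of $d$ independently and uniformly from $\mathcal L$. Call $z=(n,m)$ *crowded* if another point $(n',m')\in\mathcal B\cap\Gamma_{d_0}(z)$ has $n'\equiv n\pmod d$.

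The nonzero integer $n-n'$ has at most $1/\varepsilon$ prime factors in $\mathcal L$. So it is divisible by $d$ with probability at most $(\varepsilon|\mathcal L|)^{-K}$. By Lemma 9, the probability that $z$ is crowded is
$$\ll Px^\varepsilon(\log x)^KL^{-K}=o(1).$$
We can therefore fix $d$ so that at least half of the points of $\mathcal B$ are not crowded.

If $z$ is not crowded and $\Gamma_d(z)=\Gamma_{d_0}(z)$, then $z$ is the only point of $\mathcal B$ in its class on that component. There are $d$ classes, each with at most $D$ components. So there are at most $Dd$ such points. Together with (10), this gives
$$\tfrac12|\mathcal B|\le Dd+O(L^{K+1})\ll Px^{4\varepsilon}.$$
Summing over dyadic $N$ and renaming $\varepsilon$ proves Theorem 2. ∎
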